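\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cone}{\mathcal C}
\newcommand{\avg}{\mathop{\rlap{$\,-$}\!\int}\nolimits}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Diam}{Diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theo}{Theorem}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\par\nobreak\smallskip}
\newcommand{\rem}{\noindent{\bf Remark. }}

\title{Pinching of the Dirac spectrum and stability of the K3 surface\\
under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

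\begin{document}
\maketitle

\begin{abstract}
We prove that a closed spin $4$-manifold with Ricci curvature and volume
bounded below, bounded diameter, almost nonnegative scalar curvature and a
small Dirac eigenvalue is diffeomorphic to a K3 surface or to a torus. This
removes the upper Ricci bound from a theorem of V.~Kapovitch and J.~Lott
\cite{KL}. We also show that their volume bound cannot be removed: every
$K3\,\#\,k(S^2\times S^2)$ is almost Ricci-flat. The first result rests on two
theorems valid in all dimensions. Noncollapsed limits of manifolds with almost
parallel spinors are smooth off a set of codimension $4$, and a spin manifold
with $\Ric\ge0$ which is asymptotic to a flat cone with a parallel spinor is
Ricci-flat.
\end{abstract}

\section{Introduction}

{\bf Throughout, $M$ is a complete connected Riemannian spin manifold of
dimension $n\ge4$.} We write $S$ for its scalar curvature, $S_-$ for the
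negative part of $S$ and $D$ for its Dirac operator. If $M$ is closed,
$\lambda(M)$ is the lowest eigenvalue of $D^2$. By the formula of
A.~Lichnerowicz, a closed manifold with $S\ge0$ and $\lambda(M)=0$ has a
parallel spinor, and so is Ricci-flat. In dimension $4$ it is then a flat torus
or a hyperk\"ahler K3 surface (N.~Hitchin). The condition $\lambda(M)=0$ holds
for every metric when $\hat A(M)\neq0$, which in dimension $4$ means that the
signature is not zero.

One would like to know whether this rigidity is stable: {\sl must a spin
$4$-manifold of nonzero signature and almost nonnegative Ricci curvature be a
K3 surface?} By M.~Gromov and S.~Gallot \cite{Ga}, such a manifold has
$|\hat A|\le2$, and by \cite{CGH} its fundamental group is finite. The
strongest result known to us is the following.

\begin{theo}[V.~Kapovitch--J.~Lott, \cite{KL}]\label{KL}
Suppose that a closed spin $4$-manifold of nonzero signature has metrics $g_i$
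with $|\Ric|\le K$, $\Diam\le d$, $\Vol\ge v>0$ and $S\ge-1/i$. Then it is
diffeomorphic to a K3 surface.
\end{theo}

Its proof uses the orbifold compactness theory for two-sided Ricci bounds. It
leaves two questions open: is the upper bound on $\Ric$ needed, and is the
lower bound on the volume needed? Without the first, limit spaces need not be
orbifolds and Betti numbers need not be bounded. The geometry which arises
without the second was studied by J.~Lott in \cite{Lo}. We settle both
questions, beginning with the upper bound.

\begin{main}\label{A}
For all $K,d,v,\delta>0$ there is $\epsilon>0$ with the following property. If
$M$ is closed, of dimension $4$, and satisfies
$$\Ric\ge-K,\qquad \Diam M\le d,\qquad \Vol M\ge v,\qquad
\lambda(M)+\int_MS_-\le\epsilon,$$
then $M$ is diffeomorphic to a K3 surface or to a torus. More precisely, $M$ is
within Gromov--Hausdorff distance $\delta$ of a compact hyperk\"ahler orbifold
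and is diffeomorphic to its minimal resolution.
\end{main}

\begin{corollary}
For every $v>0$ there is $\epsilon>0$ such that a closed spin $4$-manifold of
nonzero signature with $\Ric\ge-\epsilon$, $\Diam\le1$ and $\Vol\ge v$ is
diffeomorphic to a K3 surface.
\end{corollary}

\rem Theorem \ref{A} is optimal. The lower Ricci bound is needed, since one may
take the Gromov--Lawson connected sum of a K3 surface with a tiny
$S^2\times S^2$. The volume bound is needed even in Theorem \ref{KL}, and even
if $\|\Ric\|_\infty\to0$: we show in Section \ref{opt} that
$K3\,\#\,k(S^2\times S^2)$ is almost Ricci-flat for every $k$, and that no
other homeomorphism type of nonzero signature occurs. Our constants $\epsilon$
come from compactness arguments and are not explicit. For the related problem
of the stability of tori under Ricci and integral scalar curvature bounds, see
\cite{HKMPR}.

\medskip
Two results replace the compactness theory used in \cite{KL}. The first
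recovers, with no upper curvature bound, the regularity which J.~Cheeger and
A.~Naber \cite{CN} proved under $|\Ric|\le K$.

\begin{main}\label{B}
Let $M_i$ be closed, of dimension $n$, with $\Ric\ge-K$, $\Diam\le d$,
$\Vol\ge v>0$ and $\lambda(M_i)+\int_{M_i}S_-\to0$. Then every
Gromov--Hausdorff limit of the $M_i$ is a smooth Ricci-flat manifold outside a
closed set of Hausdorff dimension at most $n-4$.
\end{main}

Theorem \ref{B} says nothing about the topology which disappears into the
singular points, because a spinor of small energy may be far from parallel at
small scales. This is the purpose of the second result. Recall T.~Colding's
theorem \cite{Co}: if $\Ric\ge0$ and $\R^n$ is a tangent cone at infinity of
$M$, then $M=\R^n$. Let $\Gamma\neq\{1\}$ be a finite subgroup of $SO(n)$
acting freely on $S^{n-1}$. If $\R^n/\Gamma$ is a tangent cone at infinity, the
spin structure of $M$ determines a lift of $\Gamma$ to $Spin(n)$ (see Section
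\ref{necks}).

\begin{main}\label{C}
Suppose that $\Ric\ge0$, that $\R^n/\Gamma$ is a tangent cone at infinity of
$M$, and that the lift of $\Gamma$ fixes a nonzero spinor. Then $M$ has a
nonzero parallel spinor. In particular it is Ricci-flat.
\end{main}

No decay of the metric or of the curvature is assumed. Both lifts of
$\{\pm1\}\subset SO(4)$ fix a spinor, so Theorem \ref{C}, Lemma \ref{orb} below
and P.~Kronheimer's classification \cite{Kr} give:

\begin{corollary}
A complete spin $4$-manifold with $\Ric\ge0$ which has $\R^4/\{\pm1\}$ as a
tangent cone at infinity is homothetic to the Eguchi--Hanson space.
\end{corollary}

\rem Parts of the method resemble the proofs of E.~Aubry's pinching theorems for $\Ric\ge n-1$
\cite{Au}. There, small eigenvalues give almost parallel sections, whose scalar
products are almost constant off a set of small volume. On the universal cover
these sections define an equivariant map of degree $\pm1$, and integrating
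their determinant measures the volume. We apply similar arguments to spinors together
with gradients of harmonic functions, on balls and on the covers of conical
annuli. What is new is that the errors are of higher order than the defect
being measured, so that the argument can be repeated through infinitely many
scales. We borrow E.~Witten's spinor argument \cite{Wi} (adapted to ALE
spaces by H.~Nakajima \cite{Na}), R.~Bartnik's expression of the mass in
harmonic coordinates \cite{Bar}, and the idea of linearizing at a cone from
J.~Cheeger and G.~Tian \cite{CT}.

\medskip
\noindent{\sc Plan of the article:} Section \ref{frames} contains the estimates
on almost parallel frames and spinors. In Section \ref{reg} we iterate them to
obtain the regularity of limit spaces. In Section \ref{necks} we build
equivariant coordinates on regions close to $\R^n/\Gamma$ and prove that they
improve at a definite rate. Theorems \ref{B} and \ref{C} are proved in Section
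\ref{BC} and Theorem \ref{A} in Section \ref{proofA}. The examples are in
Section \ref{opt}.

\section{Almost parallel frames and associated spinors}\label{frames}

\head{Conventions and tools:}
We write $\Delta=\operatorname{div}\nabla$ and $\avg$ for a mean value.
$\Psi(\delta)$ is a quantity tending to $0$ with $\delta$. For a map $u$ with
values in $\R^n$ we put
$$G^{ab}=\langle\nabla u^a,\nabla u^b\rangle,\qquad h=h(u)=G-I.$$
A {\sl sequence} is a sequence of pointed manifolds $(M_i,p_i)$ with
$\Ric\ge-K_i$, $\sup K_i<\infty$ and $\inf\Vol B_1(p_i)>0$, converging to a
space $(X,p)$. We pass to subsequences without saying so. The {\sl volume
ratio} of a ball $B_r$ is $\Vol B_r/\omega_nr^n$, where $\omega_n$ is the
volume of the Euclidean unit ball. The following facts are known.

\begin{itemize}
\item[(F1)] \cite{Co,CC1,CC2} Volumes converge to the Hausdorff measure of $X$.
If $K_i\to0$ and the volume ratio at $p$ is constant, $X$ is a metric cone. The
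points where no tangent cone splits off $\R^{k+1}$ form a set $\mathcal S^k$ of
dimension at most $k$. Outside $\mathcal S^{n-2}$ all points are {\sl regular},
that is, their tangent cone is $\R^n$.
\item[(F2)] \cite{SC,CC1,AH} The local Sobolev--Poincar\'e, mean value and
gradient inequalities hold with uniform constants. There are cut-off functions
with bounded gradient and Laplacian. Functions $f_i$ bounded in $H^1$
subconverge in $L^2$. If $u_i$ converges and has bounded gradient and
Laplacian, then $\langle\nabla f_i,\nabla u_i\rangle$ converges weakly to the
corresponding product on $X$, and strongly if $f_i$ is of the same type as
$u_i$. Smooth functions on a smooth limit are locally limits of such $u_i$.
\item[(F3)] \cite{CC1,CJN} If $\Ric\ge-\delta$ and $B_{1/\delta}$ is
$\delta$-close to a Euclidean ball, there is a harmonic $u$ with
$\avg_{B_{10}}|h|\le\Psi(\delta)$. Conversely, if $\Ric\ge-\delta$, a harmonic
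$u$ with $\avg_{B_8}|h|\le\delta$ is a $\Psi(\delta)$-Hausdorff approximation
of $B_4$ onto a Euclidean ball.
\item[(F4)] (\cite{CJN} for harmonic maps, \cite{HP,WZ} in general.) Let
$\Ric\ge-\delta$, and let $u$ be a smooth $\delta$-Hausdorff approximation of
$B_4$ onto a Euclidean ball, with $|\nabla u|+|\Delta u|\le\Lambda$. If
$\delta\le\delta(n,\Lambda)$, then $u$ is a smooth embedding on $B_3$, and
$u(B_3)$ contains the concentric ball of radius $5/2$.
\end{itemize}

Put $\gamma=\frac1{2n-2}$. The embedding $W^{1,1}\subset L^{n/(n-1)}$ shows
that, on a ball of fixed radius,
\begin{equation}\label{gain}
|f|\le C\ \text{ and }\ \avg|\nabla f|\le C\theta\quad\Longrightarrow\quad
\avg\Bigl|f-\avg f\Bigr|^2\le C\theta^{1+2\gamma}.
\end{equation}
In this section, constants $C$ depend only on $n$.

\head{Estimates on harmonic maps:}

\begin{lemma}\label{harm}
Let $\Ric\ge-\kappa$, and let $u:B_8\to\R^n$ be harmonic with
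$\avg_{B_8}|h|+\kappa\le\theta\le\delta(n)$. Then $|\nabla u|\le C$ on $B_7$,
and:

$(i)$ $\avg_{B_4}\bigl(|\nabla^2u|^2+|\nabla^2u|\bigr)\le C\theta$ and
$\avg_{B_4}|h|^2\le C\theta^{1+2\gamma}$;

$(ii)$ there is a symmetric matrix $h_0$ with $|h_0|\le C\theta$ such that, for
$t\le\frac12$,
$$\avg_{B_t}|h-h_0|\le Ct\theta+Ct^{-n}\avg_{B_1}|\Delta h|.$$
\end{lemma}

\begin{proof}
For a unit vector $w\in\R^n$, Bochner's formula gives
\begin{equation}\label{boch}
\Delta h(w,w)\ge2|\nabla^2(w\cdot u)|^2-2\kappa|\nabla(w\cdot u)|^2 .
\end{equation}
The mean value inequality bounds $|\nabla u|$. Testing \eqref{boch} against a
cut-off function then gives $\avg_{B_6}(|\Delta h|+|\nabla^2u|^2)\le C\theta$.

On $B_6$ write $h=h'+h''$, with $h'$ harmonic and $h''\in H^1_0$.
Stampacchia's estimate, which uses only the Sobolev inequality, gives
$\avg(|h''|+|\nabla h''|)\le C\avg|\Delta h|$. Hence $\avg|h'|\le C\theta$, so
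$|h'|+|\nabla h'|\le C\theta$ on $B_4$, and $\avg_{B_4}|\nabla h|\le C\theta$.
The same decomposition on $B_1$ proves $(ii)$, with $h_0$ the value of $h'$ at
the centre.

Where $|h|\le\frac12$ we have $|\nabla^2u|\le C|\nabla h|$, because
\begin{equation}\label{koszul}
2\nabla^2u^a(\nabla u^b,\nabla u^c)=\langle\nabla h^{ab},\nabla u^c\rangle
+\langle\nabla h^{ac},\nabla u^b\rangle-\langle\nabla h^{bc},\nabla u^a\rangle .
\end{equation}
The rest of $B_4$ has relative volume at most $C\theta$. By the Cauchy--Schwarz
inequality it contributes at most $C\theta$ to $\avg|\nabla^2u|$. The bound on
$\avg|h|^2$ follows from \eqref{gain}.
\end{proof}

\head{The spinors $\xi_s$:}
By (F3) and (F4), $u$ is a diffeomorphism on a simply connected set containing
$B_2$. We may suppose that it preserves the orientation. The orthonormal frame
$e_a=\sum_b(G^{-1/2})^{ab}\nabla u^b$, which we call {\sl the frame of $u$},
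lifts to the spin structure. Fix a smooth function $\zeta(h)\in[0,1]$, equal to
$1$ for $|h|\le\frac14$ and to $0$ for $|h|\ge\frac12$. For $s$ in the spin
representation, let $\xi_s$ be the spinor whose components in the lifted frame
are $\zeta(h)s$.

Put $u^c_{bd}=\nabla^2u^c(e_b,e_d)$. Differentiating the definition of $e_c$
gives, where $|h|\le\frac12$,
\begin{equation}\label{conn}
\omega_{bcd}:=\langle\nabla_{e_b}e_c,e_d\rangle
=\tfrac12\bigl(u^c_{bd}-u^d_{bc}\bigr)+O\bigl(|h||\nabla^2u|\bigr).
\end{equation}
In particular $|\nabla\xi_s|\le C|s||\nabla^2u|$ everywhere.

\head{Witten's form:}
For two spinors, let $V(\phi,\phi')$ be the vector field with components
$$V_a=\re\langle\nabla_a\phi+e_a\cdot D\phi,\phi'\rangle
=\sum_{b\ne a}\re\langle e_ae_b\nabla_b\phi,\phi'\rangle .$$
If $d\chi$ has compact support, put
$\mathcal B_\chi(\phi,\phi')=\int\langle\nabla\chi,V(\phi,\phi')\rangle$. This
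form is symmetric, since $V(\phi,\phi')-V(\phi',\phi)$ is the divergence of the
$2$-form $\re\langle e_ae_b\phi,\phi'\rangle$, $a\neq b$. If $\chi$ itself has
compact support, the Lichnerowicz formula reads
\begin{equation}\label{lich}
\int\chi\Bigl(|\nabla\phi|^2+\frac S4|\phi|^2-|D\phi|^2\Bigr)
=-\mathcal B_\chi(\phi,\phi).
\end{equation}

In general $\Delta h$ is of order $\theta$. The next lemma says that one almost
parallel spinor makes it of higher order.

\begin{lemma}\label{key}
In the setting of Lemma \ref{harm}, suppose that there is a spinor $\psi$ with
$|\psi|\le1$ and
$\avg_{B_8}\bigl(|\nabla\psi|^2+(1-|\psi|)^2\bigr)\le\theta^4$. Then
$$\avg_{B_1}|\Delta h|\le C\bigl(\theta^{1+\gamma}+\kappa\bigr).$$
\end{lemma}

\begin{proof}
Let $f$ be the vector of components of $\zeta(h)\psi$ in the lifted frame, $s$
its mean over $B_2$, and $\xi=\xi_s$. We have
$|\nabla f|\le C(|\nabla^2u|+|\nabla\psi|)$, so \eqref{gain} applies to $f$.
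The set $\{|h|>\frac14\}$ has relative volume at most $C\theta^{1+2\gamma}$.
Hence $\frac12\le|s|\le1$ and
$\avg_{B_2}|\psi-\xi|^2\le C\theta^{1+2\gamma}$.

Let $\chi$ be a cut-off function, equal to $1$ on $B_1$ and supported in $B_2$.
By symmetry,
$$\mathcal B_\chi(\xi,\xi)=\mathcal B_\chi(\psi,\psi)
+\mathcal B_\chi(\xi+\psi,\xi-\psi),$$
and therefore
$|\mathcal B_\chi(\xi,\xi)|\le
C\bigl(\theta^2+\theta^{\frac12}\theta^{\frac12+\gamma}\bigr)\Vol B_2$.

We now compute $V(\xi,\xi)$. Where $|h|<\frac14$,
$$V_a=\frac14\sum_{b\ne a}\sum_{c\ne d}\omega_{bcd}
\re\langle e_ae_be_ce_ds,s\rangle .$$
Terms with exactly three distinct indices vanish. Terms with four distinct
indices involve only the totally antisymmetric part of $\omega$, which is
$O(|h||\nabla^2u|)$ by \eqref{conn}. The others add up to
$\frac12|s|^2\sum_b\omega_{bba}$. Since $\Delta u=0$, \eqref{conn} yields
$$V(\xi,\xi)=\frac{|s|^2}8\,\nabla\tr h+O\bigl(|h||\nabla^2u|\bigr).$$
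This is trivially true where $|h|\ge\frac14$ as well. By Lemma \ref{harm} the
error has mean at most $C\theta^{1+\gamma}$. Thus
$\avg_{B_2}\chi\,\Delta\tr h\le C\theta^{1+\gamma}$. By \eqref{boch} the matrix
$\Delta h+C\kappa I$ is nonnegative, so its trace bounds its norm.
\end{proof}

\section{Sequences carrying an almost parallel spinor}\label{reg}

We say that a sequence {\sl carries an almost parallel spinor} if there are
spinors $\psi_i$, defined on balls whose radii tend to infinity, such that
$$\int_{B_R(p_i)}|\nabla\psi_i|^2+(1-|\psi_i|)^2\longrightarrow0
\qquad\text{for every }R.$$
Dividing by $\max(1,|\psi_i|)$, we may suppose $|\psi_i|\le1$. By a diagonal
argument, every tangent cone of $X$ is the limit of another such sequence. In
this section we prove:

\begin{proposition}\label{smooth}
If a sequence carries an almost parallel spinor, the regular set of its limit
$X$ is open. It is a smooth oriented Ricci-flat manifold, with a unit parallel
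spinor defined up to sign. It contains the centre of every small ball which,
after rescaling, is close enough to a Euclidean ball. Its complement is
$\mathcal S^{n-4}$.
\end{proposition}

\head{The metric is continuous in harmonic coordinates:}
Let $x$ be the centre of such a ball. We fix small constants $\tau$ and $\delta$
below. After rescaling we have $K_i\le\delta^2$, and (F3) gives positively
oriented harmonic maps $u_i$ on $B_{10}(x_i)$, where $x_i\to x$. By Lemma
\ref{harm} and (F2), $u_i$ converges to a harmonic map $u$, and $G_i$ converges
locally in $L^2$ to $G\in H^1$. We may suppose that
$\avg_{B_8(y)}|G-I|<\delta$ for all $y\in B_1(x)$.

Put $\theta_k=2^{-k}\delta$. For each such $y$ we construct matrices $T_k$,
with $T_0=I$, such that
\begin{equation}\label{iter}
\avg_{B_{8\tau^k}(y)}|T_kGT_k^t-I|<\theta_k,\qquad
|T_{k+1}T_k^{-1}-I|\le C\theta_k .
\end{equation}
Given $T_k$, rescale by $\tau^{-k}$. The Ricci curvature is then at least
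$-\theta_k^2$. For large $i$, Lemmas \ref{harm} and \ref{key} apply to $T_ku_i$
with $\theta=2\theta_k$. In the limit they give $h_0$ such that
$$\avg_{B_{8\tau^{k+1}}(y)}|T_kGT_k^t-I-h_0|\le
C\tau\theta_k+C\tau^{-n}\theta_k^{1+\gamma}.$$
Choose $\tau$ and then $\delta$ so that this is less than $\theta_k/4$, and put
$T_{k+1}=(I+h_0)^{-1/2}T_k$. This proves \eqref{iter}.

By \eqref{iter} and Campanato's criterion, $G$ is continuous and
$|G-I|\le C\delta$. By (F3) and (F4), $T_ku$ is a
$\Psi(\theta_k)\tau^k$-Hausdorff approximation on $B_{4\tau^k}(y)$, and its
image contains a neighbourhood of $T_ku(y)$. Hence $u$ is a bi-Lipschitz chart
near $x$, in which the distance of $X$ is that of the continuous metric
$g=G^{-1}$.

\head{The metric is smooth and Ricci-flat:}
Let $f_i$ be the components of $\zeta(h)\psi_i$ in the frame of $u_i$. They are
bounded in $H^1\cap L^\infty$, and converge to some $f$ with $|f|=1$. Outside
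the set $\{|h|\ge\frac14\}$, whose volume tends to $0$, the components of
$\nabla_b\psi_i$ are
$$e_b(f_i)+\tfrac14\sum\omega_{bcd}\,e_ce_df_i.$$
By \eqref{koszul}, this is linear in $\langle\nabla f_i,\nabla u_i\rangle$ and
$\langle\nabla G_i,\nabla u_i\rangle$, with bounded coefficients which converge
strongly. By (F2) we obtain in the limit $df+\omega f=0$, where $\omega\in L^2$
is the spin connection of $g$.

The curvature of $g$ lies in $H^{-1}+L^1$, which is locally a module over
$H^1\cap L^\infty$. It has the usual symmetries, as one sees by mollifying $g$.
The classical computation is therefore valid: differentiation gives
$(d\omega+\omega\wedge\omega)f=0$, and Clifford contraction gives $\Ric(g)=0$
weakly. In the harmonic coordinates $u$ this is an elliptic system
$\partial_c(g^{cd}\partial_dg_{ab})=Q_{ab}(g,\partial g)$, with $Q$ quadratic in
$\partial g$. Its continuous weak solutions are smooth.

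For two systems of coordinates, the products
$\langle\nabla u_i^a,\nabla \tilde u_i^b\rangle$ converge strongly by (F2). So
the local orientations agree, and the local parallel spinors agree up to sign.

\head{The singular set:}
We apply what precedes to the iterated tangent cones of $X$. A plane rotation
of angle $\alpha\in(0,2\pi)$ acts on spinors with eigenvalues
$e^{\pm i\alpha/2}$, so it preserves no spinor up to sign. Hence the product of
$\R^{n-2}$ with a cone of angle $\alpha<2\pi$ does not occur. If
$\R^{n-3}\times C(Z)$ occurs, it is therefore smooth and Ricci-flat off its
axis. Then $Z$ is an orientable closed surface of curvature $1$, and the cone
is $\R^n$. With (F1), this proves Proposition \ref{smooth}.\qed

\section{Necks and equivariant coordinates}\label{necks}

Let $\cone=\R^n/\Gamma$, with $\Gamma$ as in the introduction, and let
$q=\#\Gamma$. Constants may now depend on $\Gamma$.

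\begin{lemma}\label{isol}
There is $\delta_\Gamma>0$ with the following property. Let a cone be the limit
of a sequence with $K_i\to0$. If its volume ratio is at least $1/q$ and its
pointed unit ball is $\delta_\Gamma$-close to that of $\cone$, then it is
isometric to $\cone$.
\end{lemma}

\begin{proof}
The cross-section is a noncollapsed ${\rm RCD}(n-2,n-1)$ space \cite{Ke,DG}. It
is close to $S^{n-1}/\Gamma$, hence homeomorphic to it \cite{KM}. Its universal
cover is again ${\rm RCD}(n-2,n-1)$ \cite{MW} and has volume at least
$\Vol S^{n-1}$, so it is the round sphere \cite{DG}. There are only finitely
many spherical space forms of this dimension with group of order $q$.
\end{proof}

\head{From Hausdorff approximations to diffeomorphisms:}
We need the stability theorem of \cite{CC2} with a variable scale. Let $N$ be a
Riemannian $n$-manifold and $\rho>0$ a $\frac1{10}$-Lipschitz function on it.
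Suppose that the balls $B_{\rho(z)}(z)$ are relatively compact and, rescaled to
radius $1$, have uniformly bounded geometry. A map $f$ from $N$ to $M$ is a
{\sl $\delta$-chart} over a relatively compact open set $W$ if, for all
$z\in W$ and with $\rho=\rho(z)$:
\begin{itemize}
\item $\Ric\ge-\rho^{-2}$ on $B_\rho(f(z))$;
\item $f$ is a $\delta\rho$-Hausdorff approximation of $B_\rho(z)$ onto
$B_\rho(f(z))$;
\item $f^{-1}\bigl(B_{\rho/2}(f(z))\bigr)\subset B_\rho(z)$.
\end{itemize}
The map $f$ need only be defined on the union of these balls.

\begin{lemma}\label{chart}
If $\delta$ is small in terms of the geometry of $(N,\rho)$, there is a smooth
open embedding $F:W\to M$ with $d(F,f)\le\Psi(\delta)\rho$. Near each point
this estimate depends only on the local accuracy of $f$. In rescaled normal
coordinates, $F^{-1}$ has bounded gradient and Laplacian. If $W=N$ is closed,
$F$ is a diffeomorphism.
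\end{lemma}

\begin{proof}
Cover $W$, with bounded overlap, by coordinate balls of radius comparable to
$\rho$. On each of them, (F2) and a compactness argument give a smooth map from
the corresponding ball of $M$ which inverts $f$ up to $\Psi(\delta)\rho$ and
has bounded gradient and Laplacian. Let $E$ be the centre of mass of these
maps, weighted by the cut-off functions of (F2). It has the same properties.
Fix $\tau$ so small that balls of radius $4\tau\rho$ in $N$ are almost
Euclidean, and take $\delta\ll\tau$. By (F4) at scale $\tau\rho$, $E$ is an
embedding on balls of radius $3\tau\rho$ and its image contains $W$. Two points
with the same image are within $\Psi(\delta)\rho$ of each other, hence equal.
Put $F=E^{-1}$.
\end{proof}

\head{Necks:}
A sequence has a {\sl neck of type $\cone$} if there are $R_i\to\infty$, with
$K_iR_i^2\to0$, such that $(r_i^{-1}M_i,p_i)\to(\cone,0)$ whenever
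$r_i\to\infty$ and $r_i\le R_i$.

At each scale $2^j$ choose a pointed Hausdorff approximation from a ball of
$\cone$. Two consecutive ones differ, up to a small error, by an isometry of
$\cone$, so we may correct them one after the other until they almost agree. We
obtain a $\delta$-chart over $\{r_0<|x|<R_i\}$, with $r_0$ large and
$\rho=c|x|$. Using Lemma \ref{chart}, we pull back the metric and the spinors
of $M_i$ to the annulus $\{r_0<|x|<R_i\}$ of $\R^n$. For this
$\Gamma$-invariant metric, the identity map $x$ satisfies
$|\nabla x|+|x||\Delta x|\le C$. At each scale it is a Hausdorff approximation,
whose relative error tends to $0$ as $i$ and the scale tend to infinity.
Conjugating $\Gamma$ by a reflection if necessary, we suppose $x$ positively
oriented.

The annulus is simply connected, so the frame of $x$ lifts to the spin
structure. The group $\Gamma$ then acts on the components of spinors through a
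homomorphism $\Gamma\to Spin(n)$, which we may suppose independent of $i$. This
is {\sl the lift of $\Gamma$}. We call the neck {\sl admissible} if the lift
fixes a nonzero spinor. An equivariant map which is close to $x$ on some
annulus, with bounded gradient and Laplacian, defines the same lift: by (F4),
the segment joining it to $x$ consists of equivariant immersions.

Put $A_j^m=\{2^{j-m}<|x|<2^{j+m}\}$ and
$$\theta_j=2^{-nj}+\lim_{i\to\infty}\ \inf_u\ \avg_{A_j^4}|h(u)|,$$
where $u:A^4_j\to\R^n$ runs over the $\Gamma$-equivariant harmonic maps. Let
$x_j$ be the harmonic map on $A_j^5$ with boundary values $x$. After rescaling,
$\Delta x$ is bounded and tends weakly to $0$ as $i,j\to\infty$. Hence
$x_j-x\to0$ in $H^1$ and locally uniformly, and so $\theta_j\to0$.

\begin{proposition}\label{decay}
Let $\beta=n-2+\frac1{n-3}$. For every neck, $\sup_j2^{\beta j}\theta_j<\infty$.
\end{proposition}

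The proof occupies the rest of the section and does not use spinors. Note that
$n-2<\beta<n$. Estimates at scale $2^j$ are understood for $i$ large in terms
of $j$.

\head{The equivariant map $U$:}
For $j\ge j_0$, with $j_0$ large, choose equivariant harmonic maps $u_j$ with
$\avg_{A_j^4}|h(u_j)|\le2\theta_j$. We compare two consecutive ones, in the
metric rescaled by $2^{-j}$. Put $\vartheta=\theta_j+\theta_{j+1}$ and
$P^{ab}=\langle\nabla u_j^a,\nabla u_{j+1}^b\rangle$. By Lemma \ref{harm} and
the Poincar\'e inequality on a slightly smaller annulus, $P$ is
$C\vartheta$-close in $L^1$ to its mean $\bar P$, which commutes with $\Gamma$.

Where $|h(u_{j+1})|\le\frac12$ we have
$du_j=P\,(I+h(u_{j+1}))^{-1}du_{j+1}$. So
$\avg|du_j-\bar P\,du_{j+1}|\le C\vartheta$ and
$\bar P\bar P^t=I+O(\vartheta)$. The orthogonal part of $\bar P$ commutes with
$\Gamma$, and we compose $u_{j+1}$ with it. Now $u_j-u_{j+1}$ is harmonic, has
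mean zero by equivariance, and has gradient $O(\vartheta)$ in $L^1$. Doing this
for $j=j_0,j_0+1,\dots$ we obtain, in the original scale,
\begin{equation}\label{match}
2^{-j}|u_j-u_{j+1}|+|\nabla(u_j-u_{j+1})|\le C(\theta_j+\theta_{j+1})
\quad\text{on }A_j^2 .
\end{equation}
The same comparison with $x_j$ shows that $u_j$ is close to $O_jx$ for some
orthogonal $O_j$ commuting with $\Gamma$. We normalize $O_{j_0}=I$.

Let $\varphi_j=\varphi(2^{-j}|x|)$ be a partition of unity, with $\varphi_j$
compactly supported in $A_j^1$, and put $U=\sum\varphi_ju_j$ on
$\{|x|>2^{j_0}\}$. Write $\Theta_j=\theta_{j-1}+\theta_j+\theta_{j+1}$. On
$A_j^1$,
\begin{equation}\label{U}
U=u_j+v_j,\qquad 2^{-j}|v_j|+|\nabla v_j|+2^j|\Delta v_j|\le C\Theta_j .
\end{equation}
By (F4), $U$ is an equivariant embedding of degree $1$. Thus, for $\phi$
compactly supported in its image,
\begin{equation}\label{degree}
\int\phi(U)\sqrt{\det(I+h(U))}\;d\!\Vol=\int_{\R^n}\phi .
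\end{equation}
The same formula holds for each $u_j$ on $A_j^2$.

\head{An isoperimetric inequality:}
For all $R,\epsilon>0$ and $i$ large, every smooth domain
$\Omega\subset B_R(p_i)$ satisfies
\begin{equation}\label{iso}
\Vol\partial\Omega\ge(1-\epsilon)\,n\,(\omega_n/q)^{1/n}(\Vol\Omega)^{1-1/n}.
\end{equation}
We argue as in \cite{BK}. The points at time $t$ on minimizing geodesics from
$\Omega$ to $B_L(p_i)$ lie within $t(L+R)$ of $\Omega$. Differentiating the
Brunn--Minkowski inequality of \cite{CMS} at $t=0$, and using $K_i\to0$, we get
$$\frac{L+R}n\,\frac{\Vol\partial\Omega}{(\Vol\Omega)^{1-1/n}}\ge
(1-o(1))(\Vol B_L)^{1/n}-(1+o(1))(\Vol\Omega)^{1/n}.$$
Since $\lim_i\Vol B_L\ge\omega_nL^n/q$, it suffices to take $L\gg R$.

\head{Linearization:}
Suppose that Proposition \ref{decay} fails. For each $m$, let $k$ maximize
$\theta_j\min(2^{\beta j},2^{\beta m})$ over $j\ge j_0$. As $m\to\infty$ we
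have $k\to\infty$, $2^{\beta k}\theta_k\to\infty$ and
\begin{equation}\label{growth}
\theta_j\le\theta_k\max\bigl(1,2^{\beta(k-j)}\bigr)\qquad(j\ge j_0).
\end{equation}
From now on $\vartheta=\theta_k$. Choose $i=i(k)$ so large that the estimates
above hold for $j\le2k$, that $4^{2k}K_i=o(\vartheta)$, that \eqref{iso} holds
with $R=2^{2k}$ and $\epsilon=o(\vartheta)$, and that the infimum defining
$\theta_k$ is at least $\vartheta/2$. Rescale by $2^{-k}$ and compose all maps
with $O_k^{-1}$. Below, $j-k$ is fixed while $k\to\infty$.

By Lemma \ref{harm}, \eqref{U} and \eqref{growth}, the tensors
$h(U)/\vartheta$ and $h(u_j)/\vartheta$ are locally bounded in $L^{n/(n-1)}$,
and the local integrals of $|h(U)|^2$ and $|h(u_j)|^2$ are $o(\vartheta)$. Let
$H$ and $H_j$ be their weak limits. The tensor $H$ is defined on
$\R^n\setminus\{0\}$ and is $\Gamma$-invariant, and
\begin{equation}\label{Hgrowth}
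\avg_{r<|y|<2r}|H|\le C\max(1,r^{-\beta}).
\end{equation}
The $H_j$ obey the same bound on their annuli.

Put $(\mathcal LZ)^{ab}=\partial_aZ^b+\partial_bZ^a$, and let $Z_j$ be the
uniform limit of $v_j/\vartheta$. Then $H=H_j+\mathcal LZ_j$. Now test the
equation $\Delta u_j=0$ and the inequality \eqref{boch} against functions
$\phi(u_j)$. Using \eqref{degree}, and discarding the terms quadratic in $h$,
we find
\begin{equation}\label{lin}
\sum_a\partial_a\bigl(H_j^{ab}-\tfrac12\tr H_j\,\delta^{ab}\bigr)=0,\qquad
\Delta H_j\ge0 .
\end{equation}
Regard $-H$ as a variation of the Euclidean metric, and let $\dot{\Rm}$ and
$\dot{\Ric}$ be its linearized curvatures, in the sense of distributions. They
are unchanged by adding $\mathcal LZ$ to $H$. So \eqref{lin} gives
$\dot{\Ric}=\frac12\Delta H_j\ge0$.

\head{The linearized Ricci curvature vanishes:}
The average of $H$ under $O(n)$ has the form $a(r)\,dr^2+b(r)\,r^2g_{S^{n-1}}$.
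Put $\sigma=\frac12\bigl(a-(rb)'\bigr)$. By the formulas for warped products,
the average of $\dot{\Ric}$ has radial and tangential eigenvalues
$$-(n-1)\frac{\sigma'}r,\qquad-\frac{\sigma'}r-(2n-4)\frac\sigma{r^2}.$$
Hence $r^{2n-4}\sigma$ is nonincreasing. Since $\beta<2n-4$, \eqref{Hgrowth}
shows that its smooth averages over $[r,2r]$ tend to $0$ with $r$. Therefore
$\sigma\le0$.

The opposite inequality comes from \eqref{iso}. Let $\Omega_t\subset M_i$ be
the domain containing $p_i$ and bounded by the image of $\{|U|=t\}$. By
\eqref{degree},
$$q\Vol\Omega_t=\omega_nt^n-\frac{n\omega_n\vartheta}2
\int_0^t\bigl(a+(n-1)b\bigr)r^{n-1}dr+o(\vartheta).$$
Indeed, by \eqref{growth} the annuli with $j\le k-l$ contribute at most
$C\vartheta2^{-(n-\beta)l}$ to $q\Vol\Omega_t-\omega_nt^n$, and the region
inside the neck contributes $O(2^{-nk})=o(\vartheta)$. Next, with $\nu=U/|U|$
we have $|\nabla|U||=1+\frac12h(\nu,\nu)+O(|h|^2)$. The coarea formula and
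\eqref{degree} then give, weakly in $t$,
$$q\Vol\partial\Omega_t=n\omega_nt^{n-1}\Bigl(1-\frac{n-1}2\,\vartheta\,
b(t)\Bigr)+o(\vartheta).$$
Inserting both expansions in \eqref{iso}, we obtain
$$J(t):=\int_0^t\bigl(a+(n-1)b\bigr)r^{n-1}dr-t^nb(t)\ge0
\quad\text{for almost all }t.$$
But $J'=2t^{n-1}\sigma\le0$, and by \eqref{Hgrowth} the averages of $J$ over
$[t,2t]$ tend to $0$ with $t$. So $J=0$ and $\sigma=0$. Being nonnegative with
average zero, $\dot{\Ric}$ vanishes.

\head{The linearized curvature vanishes:}
The $H_j$ are now harmonic. So $\dot{\Rm}$ is a smooth harmonic Weyl tensor
satisfying the second Bianchi identity, and
$|\dot{\Rm}|\le Cr^{-2}\max(1,r^{-\beta})$. The refined Kato inequality
$|\nabla\dot{\Rm}|^2\ge\frac{n+1}{n-1}|\nabla|\dot{\Rm}||^2$ of \cite{BKN} is an
algebraic consequence of these symmetries. It shows that
$|\dot{\Rm}|^{\frac{n-3}{n-1}}$ is subharmonic. This function tends to $0$ at
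infinity. It is $o(r^{2-n})$ at the origin, because
$(\beta+2)(n-3)=(n-1)(n-2)-1$. By the maximum principle it is zero.

\head{End of the proof of Proposition \ref{decay}:}
Since $\R^n\setminus\{0\}$ is simply connected, Saint-Venant's lemma gives
$H=\mathcal LZ$. By averaging we may take $Z$ equivariant. Then
$H_j=\mathcal LW_j$ with $W_j=Z-Z_j$, and $W_j$ is harmonic by \eqref{lin}. Put
$u_j'=u_j-\vartheta\,W_j\circ u_j$. On compact subsets of $A_j^1$ the following
hold.
\begin{itemize}
\item $h(u_j')=o(\vartheta)$ in $L^1$. Indeed $h(u_j)/\vartheta$ is bounded in
$W^{1,1}$ by Lemma \ref{harm}, so its convergence to $H_j$ is strong.
\item $\Delta u_j'=-\vartheta\sum h(u_j)^{ab}(\partial_a\partial_bW_j)\circ u_j$
is $o(\vartheta)$ in $L^2$.
\item On overlaps $u_j'-u'_{j+1}=o(\vartheta)$ uniformly, by the definition of
the $W_j$. By Caccioppoli's inequality this also holds in $H^1$.
\end{itemize}
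So $U'=\sum\varphi_ju_j'$ is equivariant, with $h(U')=o(\vartheta)$ in
$L^1(A_k^4)$ and $\Delta U'=o(\vartheta)$ in $L^2(A_k^4)$. The harmonic map $u$
on $A_k^4$ with the same boundary values differs from $U'$ by $o(\vartheta)$ in
$H^1$. Thus $\avg_{A_k^4}|h(u)|=o(\vartheta)$, whereas this mean is at least
$\vartheta/2$.\qed

\section{Proof of Theorems B and C}\label{BC}

Under the hypotheses of Theorem \ref{B}, let $D^2\psi_i=\lambda(M_i)\psi_i$
with $\avg|\psi_i|^2=1$. Since $S\ge-nK$, the Lichnerowicz formula, Kato's
inequality and Moser iteration give $\|\psi_i\|_\infty\le C$. Hence
$$\avg|\nabla\psi_i|^2\le\lambda(M_i)+C\avg S_-\longrightarrow0,$$
and $|\psi_i|\to1$ in $L^2$ by the Poincar\'e inequality. So the sequence
carries an almost parallel spinor, and Theorem \ref{B} follows from Proposition
\ref{smooth} and (F1).

Under the hypotheses of Theorem \ref{C}, the tangent cones at infinity of $M$
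form a connected set, and all have volume ratio $1/q$. By Lemma \ref{isol} they
all equal $\cone$. The constant sequence $(M,p)$ therefore has an admissible
neck. On a fixed manifold, almost parallel spinors subconverge to a parallel
one. So Theorem \ref{C} is a special case of:

\begin{proposition}\label{inward}
A sequence with an admissible neck carries an almost parallel spinor. If $n$ is
even and the lift of $\Gamma$ fixes a positive spinor, the almost parallel
spinor may be taken positive.
\end{proposition}

\begin{proof}
Let $s$ be a unit spinor fixed by the lift. Lift the frame of $U$ to the spin
structure. Since $U$ is close to $x$ at scale $2^{j_0}$, it defines the same
lift of $\Gamma$. On $A_j^1$, lift the frame of $u_j$ by following the segment
from $U$ to $u_j$, and let $\xi^j$ be the corresponding spinor $\xi_s$ of
Section \ref{frames}. It is $\Gamma$-invariant, and \eqref{match} gives
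$|\xi^j-\xi^{j+1}|\le C\Theta_j$ on overlaps. So
$\xi=\sum_{j>j_0}\varphi_j\xi^j$ descends to $M_i$, where we extend it by zero
inside the neck. By Lemma \ref{harm} and Proposition \ref{decay}, for large
$j$,
\begin{equation}\label{xi}
\avg_{A^1_j}\Bigl(4^j|\nabla\xi|^2+2^j|\nabla\xi|+\bigl|1-|\xi|\bigr|\Bigr)
\le C2^{-\beta j}.
\end{equation}

Put $\mu=\beta-(n-2)>0$. Fix a large $L$, and then let $i$ be large. Balls are
centred at $p_i$, and constants are independent of $L$ and $i$. Let $\chi$ be
equal to $1$ on $B_L$ and supported in $B_{2L}$, with $|\nabla\chi|\le C/L$. By
\eqref{xi}, for $1\le R\le L$,
$$\int_{B_{2L}}|\nabla\xi|^2\le C,\qquad
\int_{B_{2L}\setminus B_R}|\nabla\xi|^2\le CR^{-\mu},\qquad
|\mathcal B_\chi(\xi,\xi)|\le CL^{-\mu}.$$

Since $K_i\to0$, we have $\int|D\phi|^2\ge\frac12\int|\nabla\phi|^2$ for
$\phi\in H^1_0(B_L)$. So there is $\phi\in H_0^1(B_L)$ minimizing
$\int_{B_L}|D(\xi+\phi)|^2$, and $\int|\nabla\phi|^2\le C$. If $s$ is positive,
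so is $\phi$. Put $\psi=\xi+\phi$. On $B_L$ the spinor $D\psi$ is harmonic and
$$\int_{B_L}|D\psi|^2=\re\int_{B_L}\langle D\psi,D\xi\rangle\le C.$$
The mean value inequality gives $|D\psi|\le CL^{-n/2}$ on $B_{L/2}$. Splitting
the middle integral at the radius $R=\sqrt L$, we find
$$\int_{B_L}|D\psi|^2\le C\bigl(L^{-n/4}+L^{-\mu/4}\bigr).$$
Since $\psi=\xi$ on the support of $\nabla\chi$, formula \eqref{lich} now gives
$$\lim_{L\to\infty}\ \limsup_{i\to\infty}\int_{B_L}|\nabla\psi|^2=0 .$$

Let $L=L_i$ tend slowly to infinity. Then $|\psi|$ converges locally in $L^2$
to a constant. By \eqref{iso}, $\phi$ is bounded in $L^{2n/(n-2)}$, so
$\avg_{A_j^1}|\phi|^2\le C2^{(2-n)j}$. Letting $j\to\infty$ and using
\eqref{xi}, we see that the constant is $1$.
\end{proof}

\section{Proof of Theorem A}\label{proofA}

Now $n=4$. Arguing by contradiction, it suffices to consider a sequence
$M_i\to X$ as in Theorem \ref{B}, and to show that $X$ is a hyperk\"ahler
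orbifold whose minimal resolution is diffeomorphic to $M_i$ for infinitely many
$i$. Indeed, this resolution is a compact K\"ahler surface with trivial
canonical bundle, hence a K3 surface or a torus. The operator $D^2$ preserves
chirality, so we may orient $M_i$ in such a way that $\psi_i$ is positive.

\head{The limits are orbifolds:}

\begin{lemma}\label{orb}
If a sequence of $4$-manifolds carries a positive almost parallel spinor, its
limit is a hyperk\"ahler orbifold with isolated singularities, whose groups lie
in $SU(2)$. If the sequence also has a neck, the limit is ALE.
\end{lemma}

\begin{proof}
By Proposition \ref{smooth}, the holonomy of the regular set preserves a
positive spinor up to sign. It therefore acts trivially on $\Lambda^+$. Each
tangent cone is smooth and Ricci-flat off its vertex. Its cross-section is then
an Einstein $3$-manifold, so the cone is $\R^4/\Gamma$. By Lemma \ref{isol} and
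connectedness, the tangent cone at a point is unique.

By Proposition \ref{smooth} the singular points are isolated. The convergence
to the tangent cone is smooth off the vertex \cite{An1}. The Gauss--Bonnet
formula on the annuli between almost round cross-sections then shows that
$\int|\Rm|^2$ is finite near a singular point. In the presence of a neck the
same argument applies at infinity. By \cite{BKN}, a conical Einstein point
singularity with $\int|\Rm|^2<\infty$ is an orbifold point, and a Ricci-flat
end with Euclidean volume growth and $\int|\Rm|^2<\infty$ is ALE.
\end{proof}

For $\Gamma\subset SU(2)$, let $S_\Gamma$ be the minimal resolution of
$\C^2/\Gamma$. The next lemma is essentially known; compare \cite{Ba}.

\begin{lemma}\label{ale}
Let $Y$ be a hyperk\"ahler ALE orbifold. Every orientation-preserving ALE chart
from its end to $\C^2/\Gamma$ agrees near infinity with a diffeomorphism from
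the minimal resolution $\hat Y$ onto $S_\Gamma$.
\end{lemma}

\begin{proof}
The surface $\hat Y$ has a nowhere vanishing holomorphic $2$-form, and a
K\"ahler metric equal to that of $Y$ outside a compact set. By the solution of
the Calabi problem on asymptotically conical K\"ahler manifolds
\cite[Theorem 2.1]{CH}, it has a hyperk\"ahler metric asymptotic to that of
$Y$. By \cite{Kr}, such a manifold belongs to a connected smooth family of ALE
spaces, with charts at infinity depending smoothly on the parameter, which
contains $S_\Gamma$. This proves the lemma for one chart.

Near infinity, two charts differ by an isotopy and an orientation-preserving
isometry of $\C^2/\Gamma$. Such an isometry comes from the normalizer
$Sp(1)\cdot N_{SU(2)}(\Gamma)$ of $\Gamma$ in $SO(4)$. The first factor is
connected. The second acts holomorphically, and so lifts to $S_\Gamma$.
\end{proof}

\head{The bubbles are hyperk\"ahler:}

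\begin{lemma}\label{bubble}
In the setting of Lemma \ref{orb}, let $z$ be a singular point of the limit,
with tangent cone $\cone=\R^4/\Gamma$. There are $y_i\to z$ and $r_i\to0$ such
that $(r_i^{-1}M_i,y_i)$ carries a positive almost parallel spinor and has a
neck of type $\cone$. One may take $R_i=s_i/r_i$, for any $s_i$ tending to $0$
slowly enough. All the orbifold groups of the new limit $Y$ have order less
than $q=\#\Gamma$.
\end{lemma}

\begin{proof}
Choose $\eta\in(0,\frac12)$ with the following property: if the limit of a
sequence with $K_i\to0$ has volume ratio in $[\frac1q,\frac1q+\eta]$ at all
radii $\ge\eta$, then its unit ball is not at distance exactly
$\delta_\Gamma/2$ from that of $\cone$. Such an $\eta$ exists, for otherwise
letting $\eta\to0$ and using (F1) would contradict Lemma \ref{isol}.

Fix a small closed ball about $z$ with no other singular point, and consider
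the corresponding balls of $M_i$. Let $r_i>0$ be the least radius at which some
point $y_i$ of this ball has volume ratio $\frac1q+\eta$. By volume convergence
and the Bishop--Gromov inequality, $r_i\to0$ and $y_i\to z$. All unit balls of
$Y$ have volume ratio at least $\frac1q+\eta$, so all densities of $Y$ exceed
$1/q$.

Let $s_i\to0$ so slowly that $s_i/r_i\to\infty$, that
$(s_i^{-1}M_i,y_i)\to\cone$, and that $\psi_i$ is still almost parallel at
scale $s_i$. At radii which are at least $r_i$ and tend to $0$, the volume
ratio at $y_i$ lies in $[\frac1q-o(1),\frac1q+\eta+o(1)]$. The distance from
the rescaled ball $B_r(y_i)$ to the unit ball of $\cone$ is continuous in $r$
and small for $r=s_i$. By the choice of $\eta$, it stays below
$\delta_\Gamma/2$ for $r_i/\eta\le r\le s_i$.

By Lemma \ref{isol}, the tangent cones at infinity of $Y$ equal $\cone$. So any
limit taken at a scale $t_i$ with $r_i\ll t_i\le s_i$ has constant volume ratio
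$1/q$. It is a cone, and hence again $\cone$. Thus we have a neck.

It remains to see that the neck is admissible. Take $j$ with $2^j$ comparable
to $R_i$ and $2^{j+6}\le R_i$. On $A_j^1$, consider the components of
$\zeta(h)\psi_i$ in the frame of $x_j$. They are equivariant under the lift of
$\Gamma$, so their mean is a fixed positive spinor. By Lemma \ref{harm} and the
Poincar\'e inequality, the norm of this mean tends to $1$. Proposition
\ref{inward} and Lemma \ref{orb} now apply.
\end{proof}

\head{The diffeomorphism:}
Apply Lemma \ref{bubble} at each singular point of $X$, then at each singular
point of the resulting bubbles, and so on. Each bubble has finitely many
singular points, and the orders of the groups decrease. We therefore obtain a
finite tree of hyperk\"ahler ALE orbifolds whose leaves are smooth.

We build a closed manifold $N_i$ from this tree. At each singular point, remove
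a small ball. Insert a long flat annulus of $\cone$, followed by a large
compact part of the bubble, scaled by $r_i$. Interpolate the metrics where the
pieces overlap.

The Hausdorff approximations of the neck can be made to agree from scale to
scale, as in Section \ref{necks}. At each end of the neck they differ from that
of the adjacent piece by an isometry of $\cone$, up to a small error. We use
these isometries as gluing maps. The approximations then combine into a
$\delta_i$-chart from $N_i$ to $M_i$, with $\delta_i\to0$. Here $\rho=c|x|$ on
the necks and on the conical ends of the pieces, and $\rho$ is comparable to
the scale of the piece elsewhere. The geometry of $(N_i,\rho)$ is uniformly
bounded because the tree is finite. By Lemma \ref{chart}, $M_i$ is
diffeomorphic to $N_i$ for large $i$.

Every piece has the orientation induced by $M_i$, so the gluing maps preserve
orientation. By Lemma \ref{ale}, inserting a leaf at a singular point amounts,
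up to diffeomorphism, to taking the minimal resolution of that point. Once all
the singular points of a bubble $Y$ have been treated, it has become $\hat Y$,
and Lemma \ref{ale} applies again. By induction, $N_i$ is diffeomorphic to the
minimal resolution of $X$.\qed

\section{Optimality of Theorem A}\label{opt}

A closed manifold is {\sl almost Ricci-flat} if it has metrics of bounded
diameter with $\|\Ric\|_\infty\to0$. It has {\sl almost nonnegative Ricci
curvature} if it has metrics of bounded diameter with $\Ric\ge-1/i$.

\begin{proposition}
For every $k\ge0$, the spin manifold $K3\,\#\,k(S^2\times S^2)$ is almost
Ricci-flat. Conversely, a closed spin $4$-manifold of nonzero signature and
almost nonnegative Ricci curvature is homeomorphic to one of these.
\end{proposition}

The construction is a variant of M.~Anderson's surgery on a short circle
\cite{An2}. He inserts a Schwarzschild metric, which would destroy the spin
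structure here. We insert instead two Taub--NUT metrics of opposite
orientations. (For Ricci-flat gluings with a single orientation, see
\cite{Fo}.)

\medskip
\noindent{\bf Example.} Let $T^4=T^3\times(\R/2\pi\delta\mathbb Z)$, with $T^3$
a fixed flat torus and $\delta\to0$. Resolve $T^4/\{\pm1\}$ by gluing in
Eguchi--Hanson metrics of size $t$ on annuli of radius comparable to $\delta$.
The Ricci curvature is $O(t^4\delta^{-6})$. With $t=\delta^2$ we get metrics on
the K3 surface with $\|\Ric\|_\infty\to0$, which are flat away from the $16$
points.

Choose $k$ disjoint closed balls, independent of $\delta$, in the regular part
of $T^3/\{\pm1\}$. Over such a ball $B$ the manifold is $B\times S^1$. Pick two
interior points $a_\pm$, and let $r_\pm$ be the distances to them. Over
$B\setminus\{a_+,a_-\}$, take a circle bundle with a connection form $\alpha$
of period $2\pi$, such that $d\alpha=\pm*d(1/2r_\pm)$ near $a_\pm$. The degrees
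at the two points are opposite, so we may arrange that the bundle and the
connection are trivial near $\partial B$. Let $w\ge0$ be smooth, equal to
$1/2r_\pm$ near $a_\pm$ and to $0$ near $\partial B$. Replace $B\times S^1$ by
the completion $Q$ of the bundle in the metric
$$(1+\delta w)\,g_{\R^3}+(1+\delta w)^{-1}\delta^2\alpha^2 .$$
Over a fixed neighbourhood of $a_\pm$ this is the Taub--NUT metric, which is
smooth and Ricci-flat. Elsewhere, in local coordinates where the fibre is
parametrized by $\delta$ times the angle, it is $O(\delta)$-close in $C^2$ to
the flat metric. Near $\partial B$ it is unchanged. So the diameter stays
bounded and $\|\Ric\|_\infty\to0$.

Let us identify the manifold. The piece $Q$ is the complement of a tubular
neighbourhood of a free orbit in $S^4$, for the suspension of the Hopf action.
Hence $Q=S^2\times D^2$, and we have performed $k$ surgeries on circles in a
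simply connected manifold. The result is $K3\,\#\,k(S^2\times S^2)$ provided
that it is spin.

The two spin structures of $\partial B\times S^1$ are distinguished by the
holonomy $\pm1$ of spinors along the fibre. For the K3 surface it is $+1$,
because its $SU(2)$-structure is parallel on the flat part. For the unique spin
structure of $Q$, the holonomy along the fibres is close to $\pm1$ outside
small fixed neighbourhoods of $a_\pm$, with constant sign. This sign is $+$,
because the Taub--NUT metric has a parallel spinor. So the spin structures
match.

\medskip
For the converse, Gallot's bound $|\hat A|\le2$ \cite{Ga} applies to $M$ and to
all its finite covers. Since $\hat A(M)$ is even and nonzero, the signature is
$\pm16$ and $M$ has no nontrivial finite cover. Its fundamental group is
virtually nilpotent \cite{KW}, hence residually finite, hence trivial. By
S.~Donaldson \cite{Do}, the intersection form has at least three hyperbolic
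summands. M.~Freedman's classification \cite{Fr} completes the proof.\qed

\end{document}
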